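\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}

\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Defect groups, fusion systems and derived equivalences of blocks with abelian hyperfocal subgroups}
\author{Claude}
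\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two blocks with abelian hyperfocal subgroups which are derived equivalent over a complete discrete valuation ring of characteristic zero have isomorphic defect groups and isomorphic fusion systems. This holds for every prime, the defect groups need not be abelian, and the proof does not use the classification of finite simple groups. Combined with the height zero theorem, it shows that if $O^p(G)$ has abelian Sylow $p$-subgroups, then the principal block of $G$ determines the Sylow $p$-subgroups and the $p$-fusion of $G$ amongst all finite groups.

A result of independent interest is that a finite abelian $p$-group with operators is determined by its modular group algebra with operators.
\end{abstract}

\section{Introduction}

Fix a prime $p$, put $k=\bar\FF_p$, and let $\cO$ be a complete discrete valuation ring of characteristic zero with residue field $k$. Donovan's conjecture attaches to each finite $p$-group a finite list of Morita equivalence classes of blocks. Over $\cO$ it was established for abelian $2$-groups by Eaton, Eisele and Livesey~\cite{eel} and for quaternion groups in~\cite{eekls}, and a general proof has been announced in~\cite{oa}. Finiteness does not tell us whether the lists belonging to different $p$-groups are disjoint. This is the first part of the following question, which goes back to Scott~\cite{sc}.

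\begin{que}\label{question}
Let $B$ and $B'$ be blocks of finite groups which are Morita equivalent, or derived equivalent, over $\cO$. Are their defect groups isomorphic? Are their fusion systems isomorphic?
\end{que}

The answer is positive for basic equivalences by~\cite{pu99}, but that is a hypothesis on the equivalence rather than on the blocks. For arbitrary equivalences there are two classical results, which lie at opposite extremes. The first is that nilpotent blocks determine their defect groups, by work of Roggenkamp and Scott~\cite{rs}, Weiss~\cite{we} and Puig~\cite{pu99}. The second, due to Bessenrodt~\cite{be}, is that Morita equivalent blocks with abelian defect groups have isomorphic defect groups. For general blocks Linckelmann~\cite{li16} showed that the rank of the quotient of a defect group by its focal subgroup is an invariant.

Nilpotent blocks and blocks with abelian defect groups both have abelian hyperfocal subgroups. We answer both parts of Question~\ref{question} for this whole class:

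\begin{thm}\label{main}
Let $B$ and $B'$ be $\cO$-blocks of finite groups with defect groups $D$, $D'$ and fusion systems $\cF$, $\cF'$. Suppose that their hyperfocal subgroups are abelian. If $B$ and $B'$ are derived equivalent, then there is an isomorphism $D\to D'$ carrying $\cF$ to $\cF'$.
\end{thm}

Rouquier~\cite{ro} conjectured that a block with abelian hyperfocal subgroup is derived equivalent to its Brauer correspondent in the normaliser of that subgroup, so that local data determine its derived category. Theorem~\ref{main} goes in the converse direction. For principal blocks the hypothesis is needed on one side only:

\begin{cor}\label{principal}
Let $G$ and $H$ be finite groups, and suppose that $O^p(G)$ has abelian Sylow $p$-subgroups. If the principal blocks of $\cO G$ and $\cO H$ are derived equivalent, in particular if $\ZZ_pG\cong\ZZ_pH$, then $G$ and $H$ have isomorphic Sylow $p$-subgroups and isomorphic $p$-fusion systems.
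\end{cor}

In the situation of Theorem~\ref{main}, $\cF$ is the fusion system of a group $R\rtimes(E\rtimes Q)$, where $R$ is the hyperfocal subgroup, $E$ is a $p'$-group and $Q=D/R$. The difficulty lies in recovering $R$ as a module for $E\rtimes Q$, and there are two obstacles. The first is that an equivalence leads only to isomorphisms between group algebras over $k$, and their linear parts see the action of $Q$ only modulo $p$. We overcome this with a logarithmic derivative. The second is that $E$ may contain reflections, so that its action cannot be read off from its ring of polynomial invariants. We detect the reflections using nilpotent elements of Hochschild cohomology over $k$, and we determine the part of $R$ on which they act using torsion in Hochschild cohomology over $\cO$.

The paper is organised as follows. Section~\ref{background} collects what we need on source algebras. In Section~\ref{gradings} we pass to hyperfocal subalgebras, and in Section~\ref{hochschild} we compute a canonical quotient of their Hochschild cohomology. Section~\ref{recover} recovers $E$ and the part of $R$ centralised by all reflections. Section~\ref{reflections} treats the rest of $R$ and completes the proofs. In Section~\ref{remarks} we indicate what remains open.

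\emph{Remark on the choice of $\cO$}: No assumption is made on ramification or on roots of unity. However $\cO$ cannot be replaced by $k$, even when $R=1$, because of the counterexamples to the modular isomorphism problem in~\cite{gmr}.

\section{Source algebras and hyperfocal subalgebras}\label{background}

Modules are finitely generated, and we write $kY$ for $k\otimes_\cO Y$. Let $B$ be a block of $\cO G$ with defect group $D$, source idempotent $i$, source algebra $A=iBi$ and fusion system $\cF$ on $D$. We identify $u\in D$ with $ui$. For $P\le D$, let $b_P$ be the block of $kC_G(P)$ containing $\Br_P(i)$. For an injective homomorphism $\theta:P\to D$ put $\Delta_\theta P=\{(\theta(u),u):u\in P\}$. We write $A(\Delta_\theta P)$ for the Brauer quotient, or $A(P)$ if $\theta$ is the inclusion. The following facts may be found in~\cite[Chapters 6 and 8]{li18}.

\begin{enumerate}
\item[(S1)] $A$ is Morita equivalent to $B$ and is a bimodule summand of $A\otimes_{\cO D}A$. The algebra $A^D$ is local, and $A(D)=kZ(D)$.
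\item[(S2)] $A$ has a $D\times D$-stable basis whose stabilisers have the form $\Delta_\theta P$ with $\theta$ in $\cF$.
\item[(S3)] If $P$ is fully centralised, then $\Br_P(i)$ generates $kC_G(P)b_P$ as a two-sided ideal.
\end{enumerate}

The \emph{hyperfocal subgroup} $R$ is generated by the subgroups $[P,\theta]$, where $P\le D$ and $\theta\in\Aut_\cF(P)$ has $p'$-order. It is strongly closed in $\cF$. Put $Q=D/R$. By~\cite[Theorem 1.8]{pu00} there is a $D$-stable unitary subalgebra $\Lambda$ of $A$ containing $R$, the \emph{hyperfocal subalgebra}, such that
$$A=\bigoplus_{uR\in Q}\Lambda u .$$
Thus $A$ is a $Q$-graded crossed product with identity component $\Lambda$.

\begin{lem}\label{symmetric}
The algebra $\Lambda$ is indecomposable. It has a $D$-invariant symmetrising form $\tau$ such that $\tau(1)=1$ and $\tau(u)=0$ for $1\ne u\in R$.
\end{lem}

\begin{proof}
Since $A^D$ is local, $D$ permutes the primitive central idempotents of $\Lambda$ transitively. Since $\Br_D(1)\neq0$, there is only one.

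Let $\tau_0$ be the restriction to $A$ of the usual symmetrising form of $\cO G$. It vanishes on $D\setminus\{1\}$, because $i\cO G$ is a free $\cO D$-module. It induces a symmetrising form on $A(D)=kZ(D)$, so $\tau_0(1)$ is a unit. Let $\tau_1$ be the composite of the projection $A\to\Lambda$ with $\tau_0$. Then $\tau_1(ab)=\tau_1(ba)$, so $\tau_1=\tau_0(z\,\cdot)$ for some $z\in Z(A)$. The two forms agree on $Z(D)$, whence $\Br_D(z)=1$ and $z$ is a unit. So $\tau_1$ is a symmetrising form for $A$, and hence for $\Lambda$. It remains to rescale it.
\end{proof}

We use Weiss' criterion in the following form.

\begin{thm}[\cite{we}, {\cite[Theorem 1.2]{msz}}]\label{weiss}
Let $N$ be a normal subgroup of a finite $p$-group $P$, and let $M$ be an $\cO P$-lattice. If $M$ is free over $\cO N$ and $M^N$ is a permutation module, then $M$ is a permutation module.
\end{thm}

Let $\Gamma$ and $\Gamma'$ be crossed products over finite $p$-groups $Q$ and $Q'$, finitely generated as $\cO$-modules, and let $\varphi:Q\to Q'$ be a homomorphism. A $\Gamma$-$\Gamma'$-bimodule $Y$ is \emph{graded} if $Y=\bigoplus_{x\in Q'}Y_x$ with $\Gamma_qY_x\Gamma'_y\subseteq Y_{\varphi(q)xy}$. Equivalently, $Y$ is induced from a module $Y_1$ for the diagonal subalgebra $\bigoplus_q\Gamma_q\otimes(\Gamma'_{\varphi(q)^{-1}})^{\rm op}$.

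\begin{lem}\label{green}
Every direct summand of a graded bimodule admits a grading. The same holds, up to isomorphism, for summands in the derived category of bounded complexes of graded bimodules.
\end{lem}

\begin{proof}
By the Krull--Schmidt theorem it suffices to know that induction preserves indecomposability. This is Green's theorem, and its proof also applies to complexes. Indeed, using a subnormal series we may suppose that we induce from a normal subgroup of index $p$. The endomorphism ring of the induced object is then graded by $C_p$, and its identity component is local with residue field $k$. Such a ring is local.
\end{proof}

\section{Derived equivalences and gradings}\label{gradings}

From now on $B'$ is a second block, derived equivalent to $B$, and its data are marked with primes. In this section $R$ and $R'$ are arbitrary. The use of Weiss' theorems to detect $p$-quotients of a fusion system comes from~\cite{pu99} and~\cite{li16}.

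\begin{prop}\label{descend}
There is an isomorphism $Q\to Q'$ and, with respect to it, a $Q$-equivariant isomorphism of graded algebras $\Psi:\HH^*(\Lambda)\to\HH^*(\Lambda')$. There is also such an isomorphism $\HH^*(k\Lambda)\to\HH^*(k\Lambda')$, compatible with $\Psi$ under reduction.
\end{prop}

\begin{proof}
By~\cite{ri} there is a two-sided tilting complex $X$ of $A$-$A'$-bimodules, which we take to be bounded with terms projective over $A'$. Make $X\otimes\cO Q'$ a complex of bimodules by
$$a(m\otimes x)a'=ama'\otimes xy\qquad(a\in A,\ a'\in A'_y),$$
and let $Q'$ act by left multiplication on the second factor. The complex $\Hom_{A'}(X,X\otimes\cO Q')$ consists of free $\cO Q'$-modules. Its complex of $Q'$-coinvariants is $\Hom_{A'}(X,X)$, whose homology is the lattice $A$ in degree zero. Since $\cO Q'$ is local, the homology of the first complex is therefore a free $\cO Q'$-module $M$ concentrated in degree zero, and the natural map $\pi:M\to A$ identifies $A$ with the coinvariants of $M$. These are isomorphic to $M^{Q'}$.

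By (S2) and Theorem~\ref{weiss}, $M$ has a $D\times D\times Q'$-stable basis $\mathfrak B$. The group $Q'$ acts freely on $\mathfrak B$, and $\pi$ maps $\mathfrak B/Q'$ to a basis of $A$. As $A^D$ is local and $\Br_D(1)\neq0$, some element $a$ of this basis is a unit of $A^D$. Lift it to $w_0\in\mathfrak B$. There is then a homomorphism $\varphi:D\to Q'$ such that $w=w_0a^{-1}$ satisfies
\begin{equation}\label{w}
\varphi(u)\,uw=wu\quad(u\in D),\qquad \pi(w)=1.
\end{equation}

We claim that $\varphi(R)=1$. Let $\theta:P\to\theta(P)$ be an isomorphism in $\cF$ with $\theta(P)$ fully centralised. By (S3) there are $x_s,y_s\in A$ with $x_su=\theta(u)x_s$ and $uy_s=y_s\theta(u)$ for $u\in P$, such that $\sum_s\Br_P(y_sx_s)=\Br_P(1)$. The elements $w$ and $\sum_sy_swx_s$ are fixed by the groups
$$\{(u,u,\varphi(u)):u\in P\}\quad\text{and}\quad\{(u,u,\varphi\theta(u)):u\in P\}$$
respectively, and they have the same non-zero image in $A(P)$. Sums over non-trivial orbits of these groups on $\mathfrak B$ have image zero. Hence some $Q'$-orbit in $\mathfrak B$ contains a fixed point of each group, and so $\varphi\theta$ is $Q'$-conjugate to $\varphi|_P$. The same conclusion follows for every morphism $\theta$ in $\cF$. If $\theta$ is an automorphism of $p'$-order, this forces $\varphi\theta=\varphi|_P$, which proves the claim. We now regard $\varphi$ as a map $Q\to Q'$.

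Let $u\in D$ act on $X\otimes\cO Q'$ as $u\otimes\varphi(u)$. The Hom complexes above have homology only in degree zero, so the corresponding morphisms in the derived category of $\cO D$-$A'$-bimodules are the $D$-fixed points of $M$ and of $A$. Thus \eqref{w} shows that $X$ is a summand of $X\otimes\cO Q'$ in that category. By (S1), $X$ is a summand of $A\otimes_{\cO D}(X\otimes\cO Q')$, which is graded with respect to $\varphi$. By Lemma~\ref{green} we may assume that $X=\bigoplus_{x\in Q'}X_x$ is graded.

Now $X=X_1\otimes_{\Lambda'}A'$, and so
$$A\cong\bigoplus_{x\in Q',\,n\in\ZZ}\Hom_{D^b(\Lambda')}(X_1,X_x[n]),$$
with $A_q$ mapping to the term with $x=\varphi(q)$ and $n=0$. The complexes $X_x$ generate the category of perfect $\Lambda'$-complexes, and those with indices in different right cosets of $\varphi(Q)$ are orthogonal in all degrees. Since $\Lambda'$ is indecomposable, $\varphi$ is onto. By symmetry $|Q|=|Q'|$, so $\varphi$ is an isomorphism.

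It follows that all the $X_x$ are isomorphic over $\Lambda'$, and that $X_1$ is a two-sided tilting complex of $\Lambda$-$\Lambda'$-bimodules. By~\cite{ri} it induces isomorphisms of Hochschild cohomology over $\cO$ and over $k$. If $\varphi(uR)=u'R'$, then $m\mapsto umu'^{-1}$ is an automorphism of $X_1$ which is semilinear for conjugation by $u$ and $u'$. This gives the equivariance.
\end{proof}

\section{Hochschild cohomology of the hyperfocal subalgebra}\label{hochschild}

Assume from now on that $R$ is abelian, of rank $r$, and put $\Omega=\Omega_1(R)$. Being abelian and strongly closed, $\Omega$ is normal in $\cF$ by~\cite[I.4.7]{ako}. Suppose that $\Omega\le P\le D$ and that $\theta\in\Aut_\cF(P)$ has $p'$-order and centralises $\Omega$. Then $\theta$ centralises $P\cap R$ and $P/(P\cap R)$, so $\theta=1$. Hence the block $b_\Omega$ is nilpotent.

Put $N=N_G(\Omega,b_\Omega)$ and $\bar\imath=\Br_\Omega(i)$. Then $\tilde A=\bar\imath\,kN\,\bar\imath$ is a source algebra of the block $kNb_\Omega$, which has defect group $D$ and fusion system $\cF$. The theorem of K\"ulshammer and Puig~\cite[Theorems 1.8 and 1.12]{kp} provides a finite group $L$ with Sylow $p$-subgroup $D$ such that $C_D(\Omega)\lhd L$, $L/C_D(\Omega)\cong\Aut_\cF(\Omega)$ and $\cF=\cF_D(L)$, together with an isomorphism of interior $D$-algebras
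\begin{equation}\label{KP}
\tilde A\cong\End_k(U)\otimes k_\alpha L .
\end{equation}
Here $k_\alpha L$ is a twisted group algebra and $U$ is an indecomposable endopermutation $kD$-module with vertex $D$, so that $p\nmid\dim U$. The isomorphism maps $\bar\imath\,kC_G(\Omega)\,\bar\imath$ onto $\End_k(U)\otimes kC_D(\Omega)$, and so $\Omega$ acts trivially on $U$.

The group $R$ is strongly closed and lies in $C_D(\Omega)=C_L(\Omega)$, so it is normal in $L$. By the hyperfocal subgroup theorem~\cite{pu00} it is a Sylow $p$-subgroup of $O^p(L)$. Thus $O^p(L)=R\rtimes E$, where the $p'$-group $E$ acts faithfully on $\Omega$ and $C_R(E)=1$. By the Frattini argument $N_L(E)$ is a complement to $R$, and therefore
\begin{equation}\label{L}
L\cong R\rtimes\bar L,\qquad\text{where }\bar L=L/R=E\rtimes Q .
\end{equation}

\begin{lem}\label{local}
There is an isomorphism of interior $R$-algebras
$$\bigoplus_{\theta\in\Aut_\cF(\Omega)}\Lambda(\Delta_\theta\Omega)\cong\End_k(U)\otimes k_\alpha(R\rtimes E)$$
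which maps $\Lambda(\Delta_e\Omega)$ onto $\End_k(U)\otimes kRe$ for each $e\in E$.
\end{lem}

\begin{proof}
The algebra $\tilde A=\bigoplus_\theta A(\Delta_\theta\Omega)$ inherits a $Q$-grading from $A$, and the left hand side is its identity component $\tilde A_1$. The algebra $k_\alpha L$ is graded by $L/O^p(L)=Q$. Consider the $\tilde A$-$k_\alpha L$-bimodule $Y=U\otimes k_\alpha L$ given by \eqref{KP}. As a $kD$-$k_\alpha L$-bimodule it has an obvious grading $(Y_q)$, and it is indecomposable because $\tilde A^D$ is local. Since $Y$ is a summand of $\tilde A\otimes_{kD}Y$, Lemma~\ref{green} gives a grading $(Y^\circ_q)$ of $Y$ as an $\tilde A$-$k_\alpha L$-bimodule. Then $\tilde A_1=\End_{k_\alpha(RE)}(Y_1^\circ)$.

Restrict $Y$ to the diagonal subalgebra of $kD\otimes(k_\alpha L)^{\rm op}$. The summand $Y^\circ_1$ is indecomposable, since it induces to $Y$, and its rank as a free right $kR$-module is $|E|\dim U$. On the other hand, the sum of the $Y_q$ over a non-central class of $Q$ is induced from a proper subgroup, so by Green's theorem its summands have rank divisible by $p$. Hence $Y^\circ_1\cong Y_z$ for some $z\in Z(Q)$. Right multiplication by a lift of $z$ identifies the interior $R$-algebras $\End_{k_\alpha(RE)}(Y_1)$ and $\End_{k_\alpha(RE)}(Y_z)$. This gives an isomorphism, and passing to Brauer quotients at the groups $\Delta_\theta\Omega$ gives one which respects the summands.
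\end{proof}

Put $\cH=\HH^*(kR)=kR\otimes H^*(R,k)$. We use the transfer maps of~\cite{li99}. These are attached to bimodules over symmetric algebras which are projective on each side; they are additive, and take tensor products of bimodules to composites. With the form of Lemma~\ref{symmetric}, the bimodule $\Lambda$ gives $Q$-equivariant maps
$$t:\HH^*(\cO R)\to\HH^*(\Lambda),\qquad t^*:\HH^*(\Lambda)\to\HH^*(\cO R),$$
and similarly over $k$. Explicitly, $t^*$ is the restriction $\res:\HH^*(\Lambda)\to H^*(R,\Lambda)$ followed by the map induced by
$$\Pi:\Lambda\to\cO R,\qquad \Pi(a)=\sum_{u\in R}\tau(au^{-1})u .$$

\begin{thm}\label{generic}
Over $k$ the following hold.
\begin{enumerate}[(i)]
\item $t^*t=(\dim U)^2\sum_{e\in E}e$.
\item $t^*$ is an algebra homomorphism from $\HH^*(k\Lambda)$ onto $\cH^E$.
\item $\HH^*(k\Lambda)$ has polynomial rate of growth $r$. If $r>0$, then $\ker t^*$ is its largest graded ideal of smaller rate of growth.
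\end{enumerate}
\end{thm}

\begin{proof}
Fix an $R\times R$-stable basis of $\Lambda$, which exists by (S2). For $e\in E$ put $U_e=\End_k(U)\otimes e$. As a $\Delta_eR$-module this is a summand of $\Lambda(\Delta_e\Omega)$, so it is a permutation module, and $\Lambda(\Delta_e\Omega)$ is induced from it.

(i) The map $t^*t$ is the transfer of the $kR$-$kR$-bimodule $k\Lambda$, so it is a sum over the orbits on the basis. Consider an orbit with stabiliser $\Delta_\theta P$. The map $\theta$ extends to $R$, since $R\lhd L$. If $P<R$, then the orbit contributes zero, because $\tr_P^R\res_P^R=0$ on $H^*(R,k)$. If $P=R$, then it contributes $\theta$. By Lemma~\ref{local} the latter case occurs only for $\theta=e\in E$. The number of such orbits is the multiplicity of $k$ as a summand of $U_e$, which is congruent to $(\dim U)^2$ modulo $p$.

(ii) Let $S_0\subseteq H^*(R,k)$ be the polynomial algebra generated by the image of $H^2(R,\ZZ)$. For $P\le R$, the $S_0$-module $H^*(P,k)$ is free if $\Omega\le P$ and torsion otherwise. Thus the torsion submodule of $H^*(R,k\Lambda)$ is the part coming from basis elements not centralised by $\Omega$, and modulo torsion every class comes from $H^*(R,(k\Lambda)^\Omega)$. So the quotient by torsion is $H^*(R,\Lambda(\Omega))$ as an algebra, and $\res$ induces an algebra homomorphism
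$$\beta:\HH^*(k\Lambda)\to H^*(R,\End_k(U)\otimes kR).$$

Let $\zeta\in\HH^n(k\Lambda)$, and let $x\in k\Lambda$ be fixed by $\Delta_\theta P\le R\times R$. As $\zeta$ is a morphism $k\Lambda\to k\Lambda[n]$ of complexes of bimodules, we have
\begin{equation}\label{stable}
x\cdot\res_P\zeta=\theta^*(\res\zeta)\cdot x\quad\text{in }H^n(\Delta_\theta P,k\Lambda).
\end{equation}
When $\Omega\le P$ we may pass to Brauer quotients at $\Delta_\theta\Omega$, as above. In particular $\res_P\beta(\zeta)$ commutes with $\End_k(U)^P$. Let $(x_s)$ be an $R$-stable basis of $\End_k(U)$, let $P_s\ge\Omega$ be the stabiliser of $x_s$, and let $(x_s^*)$ be the dual basis for the trace form. The endomorphism $y\mapsto\sum_sx_syx_s^*$ of $\End_k(U)\otimes kR$ has image $1\otimes kR$. On cohomology it sends $\beta(\zeta)$ to
$$\sum_{s\bmod R}\tr_{P_s}^R\bigl(x_s\cdot\res_{P_s}\beta(\zeta)\cdot x_s^*\bigr)=(\dim U)\,\beta(\zeta).$$
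Hence $\beta(\zeta)$ lies in $H^*(R,1\otimes kR)=\cH$. Next take $\theta=e\in E$ and $P=R$ in \eqref{stable}, with $x$ lifting a generator $y\otimes e$ of a trivial summand of $U_e$. Since $y\otimes kRe$ is a $\Delta_eR$-summand of $\Lambda(\Delta_e\Omega)$, we find that $e$ fixes $\beta(\zeta)$.

The map $t^*$ factors through $\beta$, since $\cH$ is torsion free over $S_0$. The image of $u\in R$ in the matrix algebra $\End_k(U)(R)$ is central of $p$-power order, so it is $1$. Thus $1\otimes u-u\otimes u$ is a sum of relative traces from proper subgroups of $R$, and these are killed by $\Pi$ over $k$. So $\Pi(1\otimes u)=u$, that is, $t^*=\beta$. By (i) its image is all of $\cH^E$.

(iii) The algebra $Z(k\Lambda)$ is local, so by (i) and (ii) the element $t(1)$ is a unit. Hence $k\Lambda$ is a bimodule summand of $k\Lambda\otimes_{kR}k\Lambda$ via multiplication, and $\res$ is injective. So $\ker t^*$ embeds in a finite sum of spaces $H^*(P,k)$ with $P$ of rank less than $r$. On the other hand every non-zero graded ideal of $\cH^E$ is torsion free over $S_0^E$, and so has rate of growth $r$.
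\end{proof}

Suppose that $R'$ is abelian too, and identify $Q$ with $Q'$. By Proposition~\ref{descend} and Theorem~\ref{generic}, $R$ and $R'$ have the same rank. If it is zero, then both blocks are nilpotent and $D=Q=D'$. We therefore assume that $r>0$, in which case $\Psi$ induces a $Q$-equivariant isomorphism of graded algebras
\begin{equation}\label{iso}
\cH^E\cong\cH'^{E'}.
\end{equation}

\section{Recovering the action on the hyperfocal subgroup}\label{recover}

We begin with the result on group algebras mentioned in the abstract. Logarithmic derivatives of this kind are familiar from the study of $K_1$ of group rings (see~\cite{ol}).

\begin{prop}\label{operators}
Let a finite group $H$ act on finite abelian $p$-groups $P$ and $P'$. If there is an $H$-equivariant algebra isomorphism $f:kP\to kP'$, then $P\cong P'$ as $H$-modules.
\end{prop}

\begin{proof}
Let $W$ be the ring of Witt vectors of $k$, and put $\hat P=W\otimes_\ZZ P$. The map $d:WP\to WP\otimes_\ZZ P$ given by $d(g)=g\otimes g$ is a derivation. For $u\in(WP)^\times$ let $\rho(u)\in\hat P$ be the coefficient of $1\in P$ in $u^{-1}du$. Then $\rho$ is an $H$-equivariant homomorphism. If $u=1+pa$, then
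$$u^{-1}du=\sum_{m\ge1}(-1)^{m-1}\frac{p^m}{m}\,d(a^m),$$
and the coefficient of $1$ in any element $d(b)$ is zero. So $\rho$ is defined on $(kP)^\times$.

The groups $P$ and $P'$ have the same exponent, say $p^n>1$. Let $\chi:P\to\FF_p$ be a homomorphism trivial on $\Omega_{n-1}(P)$, and let $\partial$ be the derivation $g\mapsto\chi(g)g$ of $kP$. Then $\chi(\rho(u))\in k$ is the coefficient of $1$ in $u^{-1}\partial u$. Writing $\varepsilon$ for the augmentation, we claim that
\begin{equation}\label{cartier}
\chi(\rho(u))=\varepsilon(u^{-1}\partial u)^{p^n}\qquad(u\in(kP)^\times).
\end{equation}
Write $u=1-\sum_gc_gg$. Both sides are rational functions of the $c_g$, regular where $\varepsilon(u)\neq0$, so we may work over the power series ring in indeterminates $c_g$. There $u$ is a convergent product of elements $1-cg$ with $c$ in the maximal ideal, and both sides take products to sums. For $u=1-cg$ both sides vanish if $\chi(g)=0$. Otherwise $g$ has order $p^n$, and both are equal to $-\chi(g)\sum_{m\ge1}c^{mp^n}$. This proves the claim.

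Define a $WH$-homomorphism $\gamma:\hat P\to\hat P'$ by $\gamma(1\otimes g)=\rho(f(g))$. With $J=J(kP)$ we have
$$k\otimes P/\Omega_{n-1}(P)=J/(J^2+\{x:x^{p^{n-1}}=0\}),$$
so $f$ induces an isomorphism $k\otimes P/\Omega_{n-1}(P)\to k\otimes P'/\Omega_{n-1}(P')$. By \eqref{cartier}, the matrix of the map induced by $\gamma$ on these spaces is obtained from that of $f$ by raising its entries to the power $p^n$. So this map is an isomorphism too. The same applies to the map $\gamma'$ defined by $f^{-1}$.

By Fitting's lemma applied to $\gamma'\gamma$, the module $\hat P$ is the direct sum of a summand of $\hat P'$ and a module killed by $p^{n-1}$. By symmetry, each indecomposable $WH$-module of exponent $p^n$ has the same multiplicity in $\hat P$ and $\hat P'$. For $m<n$, the map $f$ induces an isomorphism $k[P/P^{p^m}]\to k[P'/P'^{p^m}]$. So $\hat P/p^m\hat P$ and $\hat P'/p^m\hat P'$ have the same indecomposable summands of exponent $p^m$. By downward induction on $m$ we may cancel those which come from summands of $\hat P$ and $\hat P'$ of larger exponent. We conclude that $\hat P\cong\hat P'$.

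This isomorphism is defined over the Witt vectors of a finite field. Restricting scalars and applying the Krull--Schmidt theorem gives $P\cong P'$.
\end{proof}

Put $V=k\otimes\Omega$. A \emph{reflection} is a non-trivial element of $E$ which fixes a hyperplane of $V$ pointwise. Its order divides $p-1$, so there are none when $p=2$. Let $E_0\lhd\bar L$ be the subgroup generated by the reflections.

Let $\fn$ be the nilradical of $\cH$. Then $S=\cH/\fn$ is a polynomial algebra, and $\cH$ is the tensor product of $S$ with a finite dimensional local algebra. The closed points of $\Spec S$ correspond to the elements of $V$. If $p$ is odd, then $S=k[V]$, with linear forms in degree two. The use of purity below follows Prill's treatment of quotients by groups without reflections~\cite{pr}.

\begin{prop}\label{cover}
The isomorphism $S^E\cong S'^{E'}$ induced by \eqref{iso} extends to a $Q$-equivariant graded isomorphism $S\cong S'$, which identifies $E$ with $E'$ and $\bar L$ with $\bar L'$. With these identifications $E_0=E_0'$, and $C_R(E_0)\cong C_{R'}(E_0)$ as $\bar L$-modules.
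\end{prop}

\begin{proof}
Let $\fo$ be the ideal of $\cH$ generated by the elements of odd degree if $p$ is odd, and let $\fo=0$ if $p=2$. We first note that the ideals $I_m=(\fn^m+\fo)^E$ are determined by the graded algebra $\cH^E$. To see this, invert the homogeneous non-nilpotent elements of $\cH^E$. They act injectively on $\cH/(\fn^m+\fo)$. Since $E$ acts freely on a dense open subset of $V$, the localisation of $\cH$ is a Galois extension of that of $\cH^E$, and its $E$-stable ideals are generated by their invariants. So $I_m$ is the contraction to $\cH^E$ of the ideal of its localisation generated by the $m$th power of the nilradical together with, if $p$ is odd, the elements of odd degree.

Next we show that $\cH^E$ determines the ramification index $d$ of $S/S^E$ at each height one prime $\mathfrak q$ of $S^E$. If $p=2$, then $d=1$. If $p$ is odd, then $\cH/\fo=kR\otimes S$, and $T=J(kR)/J(kR)^2$ is isomorphic to $V$ as a $kE$-module. For $1\le m\le p-1$ consider the multiplication map of $S^E$-modules
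\begin{equation}\label{mult}
(I_1/I_2)^{\otimes m}\longrightarrow I_m/I_{m+1}=(\Sym^m(T)\otimes S)^E .
\end{equation}
To test surjectivity at $\mathfrak q$ we may make an \'etale base change, and so replace $E$ by the inertia group of a prime over $\mathfrak q$. If $d=1$, then the map is onto at $\mathfrak q$. Otherwise the inertia group is generated by a reflection $s$ of order $d$. Let $y$ be a linear form defining its hyperplane, and let $x_1,\dots,x_r$ be a basis of eigenvectors in $T$, with $x_2,\dots,x_r$ fixed by $s$. Locally the target of \eqref{mult} has a basis consisting of the elements $y^{\bar a}x_1^a\mu$, where $\mu$ is a monomial of degree $m-a$ in $x_2,\dots,x_r$ and $\bar a$ is the remainder of $a$ modulo $d$. The image is spanned by the elements $y^ax_1^a\mu$. So the map is onto at $\mathfrak q$ exactly when $m<d$. As $d\le p-1$, this determines $d$.

Identify $S^E$ with $S'^{E'}$. The fraction fields of $S$ and $S'$ are Galois extensions of $p'$-degree of one field, with the same ramification indices in codimension one. By Abhyankar's lemma and purity of the branch locus~\cite[X.3]{sga}, their compositum defines a connected \'etale Galois cover of $\Spec S$ of $p'$-degree. Such a cover of affine space is trivial, since it restricts to a connected tame cover of a general line. By symmetry the two fields coincide, so $S=S'$ and $E=E'$.

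The two actions of $k^\times$ defining the gradings commute with $E$ and differ by a homomorphism $k^\times\to E$, so they agree. Both $\bar L$ and $\bar L'$ are the group of pairs $(\sigma,q)\in\Aut(S)\times Q$ such that $\sigma$ extends the action of $q$ on $S^E$. The two copies of $Q$ are conjugate under $E$ by Sylow's theorem. After altering the identification by an element of $E$ they are equal. Clearly $E_0=E_0'$.

Put $\cC=\cH/\fo$, a commutative Cohen--Macaulay algebra. As $I_m=\fo^E$ for large $m$, we have $\cC^E\cong\cC'^E$. The group $E/E_0$ acts freely on an open subset of $\Spec S^{E_0}$ whose complement has codimension at least two. Over the image of the largest such subset, $\Spec\cC^{E_0}$ and $\Spec\cC'^{E_0}$ are finite \'etale covers of $\Spec\cC^E$ with the same reduction. By the invariance of \'etale covers under nilpotent thickenings~\cite[I.8]{sga}, there is a unique isomorphism between them lifting the identity. The algebras $\cC^{E_0}$ and $\cC'^{E_0}$ are Cohen--Macaulay, so taking sections gives $\cC^{E_0}\cong\cC'^{E_0}$. By uniqueness this commutes with $\bar L$ and with $k^\times$. In degree zero we obtain $(kR)^{E_0}\cong(kR')^{E_0}$.

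Write $R_0=C_R(E_0)$, so that $R=R_0\times[R,E_0]$, and similarly for $R'$. Consider the $\bar L$-equivariant algebra homomorphism
$$f:kR_0\hookrightarrow(kR)^{E_0}\cong(kR')^{E_0}\twoheadrightarrow kR_0' .$$
The argument of the first paragraph, applied to $\cC^{E_0}$, shows that the middle map takes $(J(kR)^2)^{E_0}$ to $(J(kR')^2)^{E_0}$. Also $(J(kR)/J(kR)^2)^{E_0}=J(kR_0)/J(kR_0)^2$. Hence $f$ is bijective on $J/J^2$, and so it is onto. By symmetry $|R_0|=|R_0'|$, so $f$ is an isomorphism. Now apply Proposition~\ref{operators}.
\end{proof}

\section{Reflections and the proof of the main theorem}\label{reflections}

We keep the identifications of Proposition~\ref{cover}. In the next two results $p$ is odd, so that $V=V'$ as $k\bar L$-modules. For a reflection $s$, the groups $[R,s]$ and $[R',s]$ are cyclic.

\begin{lem}\label{root}
Let $s$ be a reflection, and let $q\in Q$ normalise $\langle s\rangle$. Then $Z=[R,s]$ and $Z'=[R',s]$ are isomorphic as $\langle q\rangle$-modules.
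\end{lem}

\begin{proof}
Let $Z$ and $Z'$ have orders $p^n$ and $p^{n'}$, and let $q$ act on them as the powers $a,a'\in1+p\ZZ$. Consider the composite
$$\Theta:H^*(R',\cO)\hookrightarrow\HH^*(\cO R')\xrightarrow{\ t^*\Psi^{-1}t'\ }\cO R\otimes H^*(R,\cO)\xrightarrow{\ \varepsilon\otimes\res\ }H^*(Z,\cO).$$
It is $\cO$-linear, preserves degrees and commutes with $q$. For $m\ge1$ we have $H^{2m}(Z,\cO)\cong\cO/p^n\cO$, and $q$ acts on this as $a^{-m}$. Let $v\in V$ generate $\Omega_1(Z)$, and write $\bar F\in k[V]$ for the polynomial defined by $F\in H^*(R',\cO)$. By Theorem~\ref{generic}(i) for $B'$, a class $F$ of degree $2m$ satisfies
\begin{equation}\label{unit}
\Theta(F)\text{ generates }H^{2m}(Z,\cO)\iff\sum_{e\in E}\bar F(ev)\ne0 .
\end{equation}

Let $\mathcal S=\cO\otimes\Sym(\Hom(R',\mathbb Q/\ZZ))$. This algebra maps to $H^*(R',\cO)$, with $\Sym^m$ going to degree $2m$, and it maps onto $k[V]$. Let $\ell$ be a character of $R'$ which is faithful on $Z'$ and trivial on $C_{R'}(s)$. Then $p^{n'}\ell=0$ and $q\ell=a'^{-1}\ell$. Also $\bar\ell(v)\neq0$, since $v$ spans $[V,s]$.

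Let $\sigma$ be the automorphism of $\mathcal S$ acting on $\Sym^m$ as $a'^mq$. It has finite order, fixes $\ell$ and acts on $k[V]$ as $q$. Note that $q$ fixes $v$ and permutes the orbit $Ev$. Choose $g_0\in\mathcal S$ such that $\bar g_0$ takes the value $1$ at $v$ and $0$ on the rest of $Ev$. Put
$$g=\prod_{\sigma'\in\langle\sigma\rangle}\sigma'(g_0)^p,\qquad F=g\ell=\sum_{m\ge1}F_m ,$$
where $F_m$ is the component in $\Sym^m$. Then $p^{n'}F_m=0$ and $qF_m=a'^{-m}F_m$ for all $m$. As $\bar g$ is a $p$th power, the derivative at $x=1$ of the polynomial $\sum_e\bar F(x\cdot ev)$ is
$$\sum_m m\sum_{e\in E}\bar F_m(ev)=\sum_{e\in E}\bar g(ev)\bar\ell(ev)=|C_E(v)|\,\bar\ell(v)\neq0 .$$
By \eqref{unit} there is therefore an $m$ prime to $p$ such that $\Theta(F_m)$ generates $H^{2m}(Z,\cO)$. It follows that $n\le n'$ and $a^m\equiv a'^m\pmod{p^n}$, whence $a\equiv a'\pmod{p^n}$. By symmetry $n=n'$.
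\end{proof}

\begin{prop}\label{moved}
We have $[R,E_0]\cong[R',E_0]$ as $\bar L$-modules.
\end{prop}

\begin{proof}
By the Noether--Deuring theorem $\Omega\cong\Omega'$ as $\bar L$-modules. Write $[\Omega,E_0]=\bigoplus_j\Omega^{(j)}$ as a sum of simple $E_0$-modules. Each reflection acts non-trivially on exactly one summand, and each summand is acted on non-trivially by some reflection. So the summands are absolutely simple and pairwise non-isomorphic. By coprime action $[R,E_0]=\prod_jR^{(j)}$, where $R^{(j)}$ is the reduction modulo some $p^{n_j}$ of the $\ZZ_pE_0$-lattice lifting $\Omega^{(j)}$. The same holds for $R'$, with the same integers $n_j$, by Lemma~\ref{root} with $q=1$.

The group $\bar L$ permutes the indices. It suffices to show, for one $j$ in each orbit, that $R^{(j)}\cong R'^{(j)}$ as modules for the stabiliser $\bar L_j$. Choose $j$ so that $Q_j=Q\cap\bar L_j$ is a Sylow $p$-subgroup of $\bar L_j$. The group $\bar L_j$ acts on
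$$\Hom_{E_0}(R^{(j)},R'^{(j)})\cong\ZZ/p^{n_j}$$
through a character $\lambda$. As $\Omega\cong\Omega'$, this character is trivial modulo $p$, and so has $p$-power order. We must show that it is trivial on $Q_j$.

The image of $E_0$ in ${\rm GL}(\Omega^{(j)})$ lifts to an irreducible complex reflection group. By the Shephard--Todd classification (see the tables in~\cite{bmr}) it has at most three orbits on its reflecting hyperplanes, and three only in rank two. If $p=3$ there cannot be three, since $\FF_3^2$ has only four lines and none is fixed. So there are fewer than $p$ orbits, and $Q_j$ fixes each of them. Their lengths are prime to $p$, so $Q_j$ fixes a reflecting hyperplane. It therefore normalises $\langle s\rangle$ for some reflection $s$ acting non-trivially on $\Omega^{(j)}$. An $E_0$-isomorphism $R^{(j)}\to R'^{(j)}$ restricts to an isomorphism $[R,s]\to[R',s]$, and this restriction commutes with $Q_j$ by Lemma~\ref{root}. Hence $\lambda$ is trivial on $Q_j$.
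\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The case $R=1$ was dealt with at the end of Section~\ref{hochschild}. Otherwise Proposition~\ref{cover} identifies $\bar L$ with $\bar L'$, and Propositions~\ref{cover} and~\ref{moved} show that $R\cong R'$ as $\bar L$-modules. (For $p=2$ we have $E_0=1$, and only the former is needed.) By \eqref{L} we have $L\cong L'$. Since $\cF=\cF_D(L)$ and $\cF'=\cF_{D'}(L')$, the result follows from Sylow's theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{principal}]
An isomorphism $\ZZ_pG\cong\ZZ_pH$ may be normalised to preserve augmentations, and it then matches the principal blocks. So suppose that the principal blocks are derived equivalent. Their hyperfocal subgroups are Sylow $p$-subgroups of $O^p(G)$ and $O^p(H)$. By~\cite[Proposition 4.4]{kln}, their hyperfocal subalgebras are Morita equivalent to the principal blocks of these two groups. The latter blocks are derived equivalent by the proof of Proposition~\ref{descend}, so they have the same character heights by~\cite{br}. Now a principal block has abelian defect groups if and only if all of its irreducible characters have height zero~\cite{km,mn}. Hence $O^p(H)$ has abelian Sylow $p$-subgroups, and Theorem~\ref{main} applies.
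\end{proof}

\section{Non-abelian hyperfocal subgroups}\label{remarks}

We have not answered Question~\ref{question} in general. The arguments of Sections~\ref{hochschild} to~\ref{reflections} use the commutativity of $R$ throughout, and Proposition~\ref{operators} is false for non-abelian $2$-groups by~\cite{gmr}.

Theorem~\ref{main} also assumes that both hyperfocal subgroups are abelian. We removed one of these assumptions for principal blocks by means of the height zero theorem, which is the only place where the classification of finite simple groups enters. For arbitrary blocks the natural substitute is the conjecture of Kessar, Linckelmann and Navarro~\cite[Conjecture 1.2]{kln}, according to which $R$ is abelian exactly when all irreducible characters of $\Lambda$ have degree prime to $p$.

\begin{thebibliography}{99}

\bibitem{ako} M. Aschbacher, R. Kessar and B. Oliver, \emph{Fusion systems in algebra and topology}, London Math. Soc. Lecture Note Ser. 391, Cambridge University Press (2011).

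\bibitem{be} C. Bessenrodt, \emph{The isomorphism type of an abelian defect group of a block is determined by its modules}, J. London Math. Soc. 39 (1989).

\bibitem{br} M. Brou\'e, \emph{Isom\'etries parfaites, types de blocs, cat\'egories d\'eriv\'ees}, Ast\'erisque 181--182 (1990).

\bibitem{bmr} M. Brou\'e, G. Malle and R. Rouquier, \emph{Complex reflection groups, braid groups, Hecke algebras}, J. Reine Angew. Math. 500 (1998).

\bibitem{eekls} C. W. Eaton, F. Eisele, R. Kessar, M. Linckelmann and A. A. Schaeffer Fry, \emph{On $2$-blocks with quaternion defect groups}, arXiv:2608.12052.

\bibitem{eel} C. W. Eaton, F. Eisele and M. Livesey, \emph{Donovan's conjecture, blocks with abelian defect groups and discrete valuation rings}, Math. Z. 295 (2020).

\bibitem{gmr} D. Garc\'ia-Lucas, L. Margolis and \'A. del R\'io, \emph{Non-isomorphic $2$-groups with isomorphic modular group algebras}, J. Reine Angew. Math. 783 (2022).

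\bibitem{sga} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer (1971).

\bibitem{kln} R. Kessar, M. Linckelmann and G. Navarro, \emph{A characterisation of nilpotent blocks}, Proc. Amer. Math. Soc. 143 (2015); arXiv:1402.5871.

\bibitem{km} R. Kessar and G. Malle, \emph{Quasi-isolated blocks and Brauer's height zero conjecture}, Ann. of Math. 178 (2013).

\bibitem{kp} B. K\"ulshammer and L. Puig, \emph{Extensions of nilpotent blocks}, Invent. Math. 102 (1990).

\bibitem{li99} M. Linckelmann, \emph{Transfer in Hochschild cohomology of blocks of finite groups}, Algebr. Represent. Theory 2 (1999).

\bibitem{li16} M. Linckelmann, \emph{On automorphisms and focal subgroups of blocks}, arXiv:1612.07739.

\bibitem{li18} M. Linckelmann, \emph{The block theory of finite group algebras}, Volume 2, Cambridge University Press (2018).

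\bibitem{msz} J. W. MacQuarrie, P. Symonds and P. Zalesskii, \emph{Infinitely generated pseudocompact modules for finite groups and Weiss' theorem}, Adv. Math. 361 (2020); arXiv:1803.01740.

\bibitem{mn} G. Malle and G. Navarro, \emph{Brauer's height zero conjecture for principal blocks}, J. Reine Angew. Math. 778 (2021).

\bibitem{ol} R. Oliver, \emph{Whitehead groups of finite groups}, London Math. Soc. Lecture Note Ser. 132, Cambridge University Press (1988).

\bibitem{oa} OpenAI, \emph{Donovan's conjecture over algebraically closed fields} and \emph{Integral Donovan finiteness over Witt vectors}, preprints (September 2026), github.com/openai/math.

\bibitem{pr} D. Prill, \emph{Local classification of quotients of complex manifolds by discontinuous groups}, Duke Math. J. 34 (1967).

\bibitem{pu99} L. Puig, \emph{On the local structure of Morita and Rickard equivalences between Brauer blocks}, Progr. Math. 178, Birkh\"auser (1999).

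\bibitem{pu00} L. Puig, \emph{The hyperfocal subalgebra of a block}, Invent. Math. 141 (2000).

\bibitem{ri} J. Rickard, \emph{Derived equivalences as derived functors}, J. London Math. Soc. 43 (1991).

\bibitem{rs} K. W. Roggenkamp and L. L. Scott, \emph{Isomorphisms of $p$-adic group rings}, Ann. of Math. 126 (1987).

\bibitem{ro} R. Rouquier, \emph{Block theory via stable and Rickard equivalences}, in Modular representation theory of finite groups, de Gruyter (2001).

\bibitem{sc} L. L. Scott, \emph{Defect groups and the isomorphism problem}, Ast\'erisque 181--182 (1990).

\bibitem{we} A. Weiss, \emph{Rigidity of $p$-adic $p$-torsion}, Ann. of Math. 127 (1988).

\end{thebibliography}

\end{document}
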